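\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[prop]{Example}
\newtheorem{remark}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{im}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sVec}{\mathsf{sVec}}
\newcommand{\Vect}{\mathsf{Vec}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
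\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbK}{\mathbb K}

\begin{document}

\title[Detecting enrichment and condensation]{Detecting enrichment and condensation of modular categories in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite tensor category enriched in a modular category $\cV$ is an interface between $\cV$ and a second modular category $\cW$.
In this article, we construct such interfaces from linear maps between the mapping class group representations of $\cV$ and $\cW$.
The categories need not be semisimple, and the ground field may have any characteristic.
After a change of base to a finite symmetric tensor category, nonzero intertwiners in unbounded genus produce an interface, and injective ones exhibit $\cV$ as a category of local modules in $\cW$.

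We then determine exactly when two modular categories have the same representations.
This happens if and only if they differ by a Koszul twist of the braiding, which is a sign rule in characteristic different from $2$, and is given by a square-zero derivation in characteristic $2$.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{MP}, Morrison and Penneys introduced monoidal categories enriched in a braided category $\cV$.
With Plavnik, they showed that the tensored rigid ones correspond to rigid monoidal categories $\cT$ equipped with a braided strong monoidal functor $\cV\to Z(\cT)$, subject to the existence of an adjoint \cite[Thm.~1.2]{MPP}.
When $\cV$ and $\cT$ are finite tensor categories and the functor is a tensor functor, the adjoint always exists, and we call $\cT$ a \emph{finite $\cV$-tensor category}.
Following \cite{KZ}, its \emph{enriched center} is the centralizer of $\cV$ in $Z(\cT)$.

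The basic existence problem is to decide, for modular categories $\cV$ and $\cW$, whether some finite $\cV$-tensor category has enriched center $\cW^\rev$, the category $\cW$ with reversed braiding.
This is the relation of Witt equivalence \cite{DMNO,SY}, and it describes when two $3$-dimensional topological theories admit a topological interface.
In the semisimple unitary setting, an interface gives intertwiners between the mapping class group representations of the two theories.
We go in the opposite direction, with no assumption of semisimplicity or unitarity.

Throughout, $k$ is an algebraically closed field of any characteristic, and a \emph{modular category} is a nondegenerate finite ribbon category over $k$.

\begin{thm}
\label{thm:Enrichment}
Let $\cV$ and $\cW$ be modular categories.
Suppose that for infinitely many $g$ there is a nonzero $\Gamma_g$-equivariant linear map $H_g(\cV)\to H_g(\cW)$.
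Then there are a finite symmetric tensor category $\cE$ and a finite $(\cV\boxtimes\cE)$-tensor category $\cT$ with enriched center $\cW^\rev\boxtimes\cE$.
More precisely,
\[
Z(\cT)\simeq\cV\boxtimes\cW^\rev\boxtimes\cM^\rev,
\]
where $\cM$ is nondegenerate and contains $\cE$ as a subcategory equal to its own centralizer.
\end{thm}

Here, $\Gamma_g$ is the signature central extension of the mapping class group of a surface of genus $g$ with one boundary circle.
It acts on $L_\cV^{\otimes g}$, where $L_\cV$ is the coend of $\cV$, once a normalized integral has been chosen \cite{Lyu,KL}.
We put
\[
H_g(\cV):=\cV(P\to L_\cV^{\otimes g})
\]
for a projective generator $P$; see \S\ref{sec:MCG}.
We regard $H_g(\cV)$ only as a vector space with a group action.
In particular, the maps in Theorem \ref{thm:Enrichment} need not respect boundary labels, vacuum vectors, or gluing, and the maps in different genera may be unrelated.

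The change of base from $\Vect$ to $\cE$ cannot be omitted, even for fusion categories over $\mathbb C$ (Example \ref{ex:Semion}).
In characteristic zero, there are at most sixteen possible Witt classes for $\cM$ (Corollary \ref{cor:CharZero}).

Witt equivalence is generated by \emph{condensation}, the passage to local modules over a simple commutative algebra.
The representations also see this finer, directed relation.

\begin{thm}
\label{thm:Condensation}
Suppose that for infinitely many $g$, the representation $H_g(\cV)$ embeds in a direct sum of copies of $H_g(\cW)$.
Then there are a finite symmetric tensor category $\cE$, a simple commutative algebra $B\in\cW\boxtimes\cE$ with trivial twist, and a twist-preserving braided equivalence
\[
\cV\boxtimes\cE\simeq(\cW\boxtimes\cE)_B^{\loc}
\]
which restricts to the free module functor on $\cE$.
Moreover, $\FPdim(B)^2=\FPdim(\cW)/\FPdim(\cV)$.
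\end{thm}

As an application, we find exactly how much of a modular category its representations remember.
A \emph{Koszul twist} of $\cV$ has the same tensor structure and the same twist $\theta$, while the braiding $c$ is replaced as follows.
\begin{itemize}
\item
If $\operatorname{char}k\neq2$, choose a tensor automorphism $z$ of $\id_\cV$ with $z^2=1$, and use the braiding
$c\circ\frac12(1+z\otimes1+1\otimes z-z\otimes z)$.
\item
If $\operatorname{char}k=2$, choose an endomorphism $d$ of $\id_\cV$ with $d_{X\otimes Y}=d_X\otimes1+1\otimes d_Y$ and $d^2=0$, and use the braiding $c\circ(1+d\otimes d)$.
\end{itemize}

\begin{thm}
\label{thm:Equivalence}
For modular categories $\cV$ and $\cW$, the following are equivalent:
\begin{enumerate}
\item
For some choice of projective generators and normalized integrals, $H_g(\cV)\cong H_g(\cW)$ for infinitely many $g$.
\item
For some such choice, $H_g(\cV)\cong H_g(\cW)$ for all $g\geq1$.
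\item
$\cW$ is ribbon equivalent to a Koszul twist of $\cV$.
\end{enumerate}
\end{thm}

In particular, the representations determine the underlying tensor category.
Finite dimensional Hopf algebras with tensor equivalent module categories are Drinfeld twists of one another \cite{Sch}, so we obtain the following.

\begin{cor}
A finite dimensional factorizable ribbon Hopf algebra $H$ over $k$ is determined up to Drinfeld twist by the representations of $\Gamma_g$ on $(H^*)^{\otimes g}$, for $g$ in any infinite set.
\end{cor}

\begin{remark}
Genus one is not enough: Mignard and Schauenburg found inequivalent modular fusion categories with equal modular data \cite{MS}.
Wen and Wen separated these examples using other surfaces, and proposed the representations in all genera as a complete invariant \cite{WW}.
That a Lagrangian algebra gives invariant vectors is well known; see, for example, \cite{KKOSS}.
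That such vectors account for all invariants in large genus is stated as a conjecture in \cite{Bar}, and is used in \cite{DS}.
Freed and Teleman showed that a semisimple theory with a nonzero \emph{fully local} boundary theory comes from a fusion category \cite{FT}.
We are not aware of a published proof of any of the three theorems above.
\end{remark}

\subsection{The algebra of coinvariants}

Put $\cB=\cV\boxtimes\cW^\rev$.
The $\Gamma_g$-coinvariants of the objects $L_\cB^{\otimes g}$ form a graded commutative algebra $R$ in the ind-completion of $\cB$, and intertwiners in genus $g$ are linear functionals on $R_g$.
This algebra is modelled on the ring of components of Hurwitz spaces \cite{EVW} and on stabilization in \cite{DT}.

Under our hypotheses, $R$ has infinite length.
In \S\ref{sec:Generic} we construct generic points for commutative domains in $\Ind(\cB)$, and in \S\ref{sec:Coinvariants} we use them to find a simple quotient $A$ of $R$ of finite length.
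In the language of \cite{MPP}, $A$ is a $\cB$-monoidal category with one object, and its completion is the category of free $A$-modules.
Our interface is $\cT=\cB_A$.

\subsection{The symmetric base}

The map $L_\cB\to A$ gives an endomorphism of each free $A$-module.
In \S\ref{sec:Enrichment}, we show that invariance under pure braids makes the images of these endomorphisms generate a symmetric category $\cE$ of local modules.
Invariance under the $S$-move then makes $\cE$ its own centralizer.
The argument uses no traces and divides by no dimensions, which is why it works in every characteristic.

We prove Theorem \ref{thm:Condensation} in \S\ref{sec:Condensation}.
The last step there follows the description of algebras in a product of braided fusion categories in \cite{DNO}.
Finally, in positive characteristic, $\cE$ need not have a super fiber functor.
In \S\ref{sec:Equivalence}, we show that an equivalence over $\cE$ nevertheless descends to the pointed part of $\cE$, where theorems of Etingof and Gelaki apply.

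\section{Modular categories and enriched categories}

We follow \cite{EGNO}.
Composition is written from right to left, and associators and unitors are suppressed.
Tensor functors are exact, and tensor subcategories are closed under subquotients.
A tensor functor is \emph{surjective} if every object of the target is a subquotient of an object in the image.
Duals have $\ev_X:X^\vee\otimes X\to\one$ and $\coev_X:\one\to X\otimes X^\vee$.

\subsection{Braided finite tensor categories}

Let $\cB$ be a finite tensor category.
The length of $X\in\cB$ is at most $\FPdim(X)$, so $\dim\End(X)\leq\FPdim(X)^2$.
For a projective generator $P$ and $X\neq0$, the ratio $\dim\cB(P\to X)/\FPdim(X)$ lies between two positive constants.
For an algebraically closed field $\bbK\supset k$, we write $X\mapsto X_\bbK$ for extension of scalars $\cB\to\cB_\bbK$.

Suppose $\cB$ is braided.
We put $c^2_{X,Y}=c_{Y,X}c_{X,Y}$, and write $\cE'$ for the centralizer of a tensor subcategory $\cE$.
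We call $\cB$ \emph{nondegenerate} if $\cB'=\Vect$.
By \cite{Shi}, this is equivalent to nondegeneracy of the Hopf pairing on the coend, so it is preserved by Deligne products and by extension of scalars.
Also by \cite{Shi}, if $\cB$ is nondegenerate, then
\begin{equation}
\label{eq:Centralizer}
\FPdim(\cE)\FPdim(\cE')=\FPdim(\cB).
\end{equation}
The category $\cB^\rev$ has the inverse braiding and the inverse twist.
Symmetric categories always carry the trivial twist.

\subsection{Commutative algebras}

Let $A$ be a commutative algebra in $\cB$ with multiplication $m$.
A right $A$-module $(M,\rho_M)$ has the left action $\lambda_M=\rho_Mc_{M,A}^{-1}$, which makes the category $\cB_A$ of right modules monoidal.
The free module functor $F(X)=X\otimes A$ lifts to a braided functor $\cB\to Z(\cB_A)$.
Under $FX\otimes_AM=X\otimes M$ and $M\otimes_AFX=M\otimes X$, the half-braiding of $FX$ is $c_{X,M}$.
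A module is \emph{local} if $\rho_Mc^2_{M,A}=\rho_M$.
The local modules form a category $\cB_A^\loc$ with braiding induced by $c$.

We rely on the following results.

\begin{thm}[{\cite[main theorem]{CSZ}, \cite[\S\S5--6]{SY}}]
\label{thm:Cited}
Let $\cB$ be a braided finite tensor category.
\begin{enumerate}
\item
An algebra in $\cB$ is exact if and only if it has no nonzero nilpotent ideal, if and only if it is a finite product of simple algebras.
\item
If $A$ is simple and commutative, then $\cB_A$ is a finite tensor category, and $\cB_A^\loc$ is a tensor subcategory.
We have $\FPdim(\cB_A)=\FPdim(\cB)/\FPdim(A)$ and $\FPdim_\cB(M)=\FPdim(A)\FPdim_{\cB_A}(M)$.
\item
If in addition $\cB$ is nondegenerate, then so is $\cB_A^\loc$, and $X\boxtimes M\mapsto FX\otimes_AM$ lifts to a braided equivalence $\cB\boxtimes(\cB_A^\loc)^\rev\simeq Z(\cB_A)$.
\item
Let $\cT$ be a finite $\cB$-tensor category such that $G:\cB\to\cT$ is surjective, with right adjoint $G^R$.
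Then $A=G^R(\one)$ is a simple commutative algebra, and $G^R$ induces an equivalence of $\cB$-tensor categories $\cT\simeq\cB_A$.
\end{enumerate}
\end{thm}

We also need the following standard fact when $\cB$ is degenerate, so we include the proof.

\begin{lem}
\label{lem:EnrichedCenter}
For a simple commutative algebra $A$ in any braided finite tensor category $\cB$, the enriched center of $\cB_A$ is $(\cB_A^\loc)^\rev$.
\end{lem}
\begin{proof}
Suppose $M\in Z(\cB_A)$ centralizes $\cB$, so that its half-braiding with $FX$ is $c_{X,M}^{-1}$.
Since every module is a quotient of a free module, this determines the half-braiding.
Naturality with respect to $m:FA\to A$ gives $\lambda_Mc_{A,M}^{-1}=\rho_M$, so $M$ is local.
Conversely, if $M$ is local, the maps $c_{N,M}^{-1}$ descend to a half-braiding $M\otimes_AN\to N\otimes_AM$ of this kind, and all maps of local modules respect it.
\end{proof}

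\subsection{Mapping class group representations}
\label{sec:MCG}

Let $\cB$ be modular.
Its coend $L=L_\cB=\int^XX^\vee\otimes X$, with structure maps $i_X$, is a Hopf algebra in $\cB$ with counit $\varepsilon$ given by $\varepsilon i_X=\ev_X$, and $\FPdim(L)=\FPdim(\cB)$.
Each $X$ has the coaction
\[
\delta_X=(1\otimes i_X)(\coev_X\otimes1):X\to X\otimes L.
\]
Let $\Omega_X\in\End(X\otimes L)$ be induced by the maps $c^2_{X,Y^\vee}\otimes1_Y$, and let $\Omega\in\End(L\otimes L)$ be induced by the maps $1_{X^\vee}\otimes\Omega_X$.
The Hopf algebra $L$ has a two-sided integral $\Lambda:\one\to L$.
We call $\Lambda$ \emph{normalized} if $(\varepsilon\otimes\varepsilon)\Omega(\Lambda\otimes\Lambda)=1$, which determines it up to sign.
Set $S=(\varepsilon\otimes1)\Omega(1\otimes\Lambda)$, or equivalently,
\begin{equation}
\label{eq:S}
(1_X\otimes S)\delta_X=\Omega_X(1_X\otimes\Lambda).
\end{equation}

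Let $\Sigma_g$ be the surface of genus $g$ with one boundary circle.
These surfaces, together with connected relative cobordisms carrying an integer signature weight, form a braided monoidal category under boundary connected sum.
Evaluating tangle presentations of cobordisms, with $\Lambda$ on the surgery components, gives a braided monoidal functor to $\cB$ which sends $\Sigma_g$ to $L^{\otimes g}$ \cite{KL,Ker}; see also \cite[Thm.~1.2]{BD}, where the end is used in place of the coend.
Let $\Gamma_g$ be the group of weighted mapping cylinders of $\Sigma_g$, a central extension of the mapping class group by $\mathbb Z$.
Its action on $L^{\otimes g}$ is Lyubashenko's \cite{Lyu}.
We use the following features of this construction.
\begin{itemize}
\item[(M1)]
The image of $\Gamma_g\times\Gamma_h$ in $\Gamma_{g+h}$ acts by the tensor product, and $c_{L^{\otimes g},L^{\otimes h}}$ is the action of an element of $\Gamma_{g+h}$.
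\item[(M2)]
A framed pure braid on $2g$ strands acts on each $X_1^\vee\otimes X_1\otimes\dots\otimes X_g^\vee\otimes X_g$, and so on $L^{\otimes g}$.
This is the action of an element of $\Gamma_g$.
\item[(M3)]
The map $S$ is the action of an element of $\Gamma_1$.
Its copies on the $g$ handles, the elements in (M2), and the central $\mathbb Z$ generate $\Gamma_g$.
A generator of $\mathbb Z$ acts by the scalar $\varepsilon T\Lambda$, where $Ti_X=i_X(1\otimes\theta_X)$.
\item[(M4)]
The actions are compatible with ribbon equivalences, Deligne products, and extension of scalars.
\end{itemize}

\begin{lem}
\label{lem:Dual}
Let $\cW$ be modular with a normalized integral.
There is a normalized integral for $\cW^\rev$ such that for $g\geq2$, we have $L_{\cW^\rev}^{\otimes g}\cong(L_\cW^{\otimes g})^\vee$ as objects with an action of $\Gamma_g$.
\end{lem}
\begin{proof}
The identity functor, with the braiding as tensorator, identifies $\cW^\rev$ with the mirror image of $\cW$, in which the order of tensor products is reversed and the braiding and twist are inverted.
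We use the same integral for the mirror image.
Evaluating a tangle there amounts to evaluating its reflection in $\cW$.
The reflected tangle presents the cobordism with opposite orientation and opposite weight.
Hence $\gamma\in\Gamma_g$ acts for $\cW^\rev$ as $r\gamma r^{-1}$ acts for $\cW$, where $r$ is a reflection of $\Sigma_g$, and conjugation by $r$ inverts the central $\mathbb Z$.

The cylinder $\Sigma_g\times[0,1]$, with one end parametrized using $r$, is a cobordism $\Sigma_{2g}\to\Sigma_0$ which makes $\Sigma_g$ its own dual.
It is unchanged by applying $r\gamma r^{-1}$ and $\gamma$ to the two ends.
Its weight is unchanged too, since the change of weight is a homomorphism from the mapping class group to $\mathbb Z$, and that group has finite abelianization.
The image of this cylinder in $\cW$ is an invariant perfect pairing.
\end{proof}

\section{Generic points of commutative algebras}
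\label{sec:Generic}

In this section, $\cB$ is any braided finite tensor category.
For subobjects $X,Y$ of an algebra in $\Ind(\cB)$, we write $XY$ for the image of $X\otimes Y$ under multiplication.

\begin{defn}
A nonzero commutative algebra $Q$ in $\Ind(\cB)$ is a \emph{domain} if $XY\neq0$ for all nonzero subobjects $X,Y\subset Q$.
\end{defn}

\begin{thm}
\label{thm:Generic}
Let $Q$ be a domain.
There are an algebraically closed field $\bbK\supset k$, a simple commutative algebra $A\in\cB_\bbK$, and a surjective algebra map $Q_\bbK\to A$ such that
\[
\Hom(X,Q)\longrightarrow\cB_\bbK(X_\bbK\to A)
\]
is injective for all $X\in\cB$.
\end{thm}

The construction is an analog of the Martindale ring of quotients \cite{Mar}.
The comparison of $n!$ with an exponential in Step 3 goes back to \cite{Del}; see \cite{EP} for its use in braided categories.

\begin{proof}
\underline{Step 1: Fractions.}
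Call a left $Q$-module \emph{torsion} if each of its subobjects of finite length is annihilated by a nonzero subobject of $Q$.
Torsion modules are closed under subquotients and directed unions.
They are also closed under extensions.
Indeed, suppose $X$ has finite length and $YX$ lies in a torsion submodule, where $0\neq Y\subset Q$.
We may take $Y$ of finite length, so some $Y'\neq0$ annihilates $YX$, and then $Y'Y\neq0$ annihilates $X$.

Let $\cQ$ be the Serre quotient of the category of left $Q$-modules by the torsion modules.
The module $Q$ has no nonzero torsion submodule.
Left ideals are two-sided, and $Q/I$ is torsion for each nonzero ideal $I$.
Thus $Q$ is a simple object of $\cQ$.
For $X\in\cB$, the exact functor $M\mapsto M\otimes X$ preserves torsion modules, so it descends to an exact endofunctor of $\cQ$.
Define
\[
\bbA(X):=\cQ(Q\otimes X\to Q).
\]
This is a left exact contravariant functor of $X$.
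It has an associative unital product
\[
\bbA(X)\times\bbA(Y)\to\bbA(X\otimes Y),\qquad a\cdot b:=b\circ(a\otimes1_Y).
\]
The map $\Hom(X,Q)\to\bbA(X)$ given by $x\mapsto m(1\otimes x)$ is multiplicative.
It is injective because $Q$ has no torsion.

\underline{Step 2: Commutativity.}
An element of $\bbA(X)$ is represented by a $Q$-linear map to $Q$ from a submodule of $Q\otimes X$ with torsion quotient.
Such a submodule contains $I\otimes X$ for some nonzero ideal $I$.
So we may represent $a\in\bbA(X)$ and $b\in\bbA(Y)$ by $Q$-linear maps $a:I\otimes X\to Q$ and $b:I\otimes Y\to Q$.

Since $m=mc=mc^{-1}$, left linearity of $a$ gives
\[
a(m\otimes1_X)=m(a\otimes1_I)(1_I\otimes\sigma)\qquad\text{on }I\otimes I\otimes X,
\]
both for $\sigma=c_{I,X}$ and for $\sigma=c_{X,I}^{-1}$.
(Move the second copy of $I$ to the far left, take it out of $a$, and move it back to the far right on the same side of the other strands.)
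By left linearity of $b$, for either choice of $\sigma$,
\begin{equation}
\label{eq:Product}
(a\cdot b)(m\otimes1_X\otimes1_Y)=m(a\otimes b)(1_I\otimes\sigma\otimes1_Y).
\end{equation}
Take $\sigma=c_{X,I}^{-1}$, and substitute $m(a\otimes b)=m(b\otimes a)c_{I\otimes X,I\otimes Y}$.
The right side becomes
\[
m(b\otimes a)(1_I\otimes c_{I,Y}\otimes1_X)(c_{I,I}\otimes c_{X,Y})=(b\cdot a)(m\otimes c_{X,Y}),
\]
where we used \eqref{eq:Product} for $b\cdot a$ with the other choice of $\sigma$.
As $I^2\neq0$, we conclude that
\begin{equation}
\label{eq:Commutative}
a\cdot b=(b\cdot a)\circ c_{X,Y}.
\end{equation}
In particular, the division ring $\bbF=\bbA(\one)$ is a field, and the product is $\bbF$-bilinear.

\underline{Step 3: Finiteness.}
Since $Q$ is simple in $\cQ$, elements $a_1,\dots,a_n\in\bbA(X)$ are linearly independent over $\bbF$ exactly when the map $Q\otimes X\to Q^{\oplus n}$ they define is an epimorphism.
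Tensoring with $Y$ preserves epimorphisms.
Hence
\begin{equation}
\label{eq:Independent}
\text{if $(a_i)$ and $(b_j)$ are linearly independent, then so is $(a_i\cdot b_j)$.}
\end{equation}
If $a_1,\dots,a_n\in\bbA(X)$ are independent, their $n!$ products in all possible orders are therefore independent.
By \eqref{eq:Commutative}, each of these is $(a_1\cdots a_n)\circ\beta$ for some $\beta\in\End(X^{\otimes n})$.
Thus
\[
n!\leq\dim_k\End(X^{\otimes n})\leq\FPdim(X)^{2n},
\]
which bounds $n$.
So $\bbA(X)$ is finite dimensional over $\bbF$.

\underline{Step 4: The algebra.}
Let $\bbK$ be an algebraic closure of $\bbF$, and let $P$ be a projective generator of $\cB$.
The finite dimensional $\End(P_\bbK)$-module $\bbA(P)\otimes_\bbF\bbK$ defines an object $A_0\in\cB_\bbK$.
By left exactness,
\[
\cB_\bbK(X_\bbK\to A_0)=\bbA(X)\otimes_\bbF\bbK.
\]
Using a presentation of $A_0$ by copies of $P_\bbK$, the product on $\bbA$ makes $A_0$ a commutative algebra, and Step 1 gives an algebra map $Q_\bbK\to A_0$.

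By \eqref{eq:Independent}, the product of two nonzero maps $P_\bbK\to A_0$ is nonzero, so $A_0$ is a domain.
Also $\cB_\bbK(\one\to A_0)=\bbK$.
Both properties pass to the image $A$ of $Q_\bbK$.
By Theorem \ref{thm:Cited}(1), $A$ is simple.
\end{proof}

\section{The algebra of coinvariants}
\label{sec:Coinvariants}

From now on, $\cV$ and $\cW$ are modular categories with normalized integrals, $\cW^\rev$ has the integral from Lemma \ref{lem:Dual}, and
\[
\cB=\cV\boxtimes\cW^\rev,\qquad L=L_\cB=L_1\boxtimes L_2,\qquad L_1=L_\cV,\qquad L_2=L_{\cW^\rev}.
\]
We regard $\cV$ and $\cW^\rev$ as subcategories of $\cB$, and put $D=\FPdim(\cV)=\FPdim(L_1)$.

\subsection{Intertwiners to coinvariants}

\begin{defn}
Let $R_0=\one$, and for $g\geq1$ let
\[
R_g=L^{\otimes g}\Big/\sum_{\gamma\in\Gamma_g}\im(\gamma-1).
\]
By (M1), $R=\bigoplus_gR_g$ is a quotient of the tensor algebra of $L$, and it is commutative.
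\end{defn}

\begin{defn}
The \emph{left kernel} of a morphism $h$ with source $L^{\otimes g}=L_1^{\otimes g}\boxtimes L_2^{\otimes g}$ is the largest subobject $K\subset L_1^{\otimes g}$ such that $h$ vanishes on $K\boxtimes L_2^{\otimes g}$.
For a graded ideal $I\subset R$, we write $K_g(I)$ for the left kernel of $L^{\otimes g}\to(R/I)_g$, and we put $K_g=K_g(0)$.
\end{defn}

Let $P_1\in\cV$ and $P'\in\cW$ be the projective generators used to define $H_g(\cV)$ and $H_g(\cW)$.
The functor $X^\vee\mapsto\cW(P'\to X)^*$ is exact and faithful, so it is represented by a projective generator $P_2$.
Put $P=P_1\boxtimes P_2$.
By Lemma \ref{lem:Dual}, for $g\geq2$ we have an isomorphism of representations
\begin{equation}
\label{eq:Bilinear}
\cB(P\to L^{\otimes g})\cong H_g(\cV)\otimes H_g(\cW)^*.
\end{equation}
A morphism $h$ as above thus gives a bilinear map on $H_g(\cV)\times H_g(\cW)^*$.
The left kernel of this bilinear map is an $\End(P_1)$-submodule of $H_g(\cV)$, so it equals $\cV(P_1\to K)$.

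\begin{lem}
\label{lem:Hypotheses}
Under the hypothesis of Theorem \ref{thm:Enrichment}, $R_g\neq0$ for all $g$.
Under the hypothesis of Theorem \ref{thm:Condensation}, $K_g=0$ for all $g$.
\end{lem}
\begin{proof}
Since $P$ is projective, \eqref{eq:Bilinear} gives
\[
\Hom_{\Gamma_g}(H_g(\cV),H_g(\cW))\cong\cB(P\to R_g)^*,
\]
and the common kernel of all these intertwiners is $\cV(P_1\to K_g)$.
This proves each claim for infinitely many $g$.
The claims for all $g$ follow from $R_{g+h}=R_gR_h$ and $K_g\otimes L_1^{\otimes h}\subset K_{g+h}$.
\end{proof}

\subsection{Coinvariants to simple algebras}

\begin{defn}
\label{defn:Point}
A \emph{point} of $R$ is a simple commutative algebra $A\in\cB$ with a nonzero morphism $f:L\to A$ such that the products
\[
f^{(g)}:L^{\otimes g}\xrightarrow{f^{\otimes g}}A^{\otimes g}\to A\qquad(g\geq0)
\]
are jointly epimorphic, and $f^{(g)}$ is $\Gamma_g$-invariant for all $g\geq1$.

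The map $f$ extends to a pairing $\tilde f:FL_1\otimes_AFL_2\to A$ in $\cB_A$.
We call the point \emph{faithful} if there is no nonzero submodule $U\subset FL_1$ such that $\tilde f$ vanishes on $U\otimes_AFL_2$.
\end{defn}

\begin{prop}
\label{prop:Points}
\mbox{}
\begin{enumerate}
\item If $R_g\neq0$ for all $g$, then $R$ has a point.
\item If $K_g=0$ for all $g$, then $R$ has a faithful point.
\end{enumerate}
\end{prop}
\begin{proof}
\underline{Step 1: A domain.}
In case (1), call a graded ideal $I$ \emph{good} if $(R/I)_g\neq0$ for all $g\geq1$.
In case (2), call it good if $K_g(I)=0$ for all $g\geq1$; this again implies $(R/I)_g\neq0$.
The zero ideal is good.
Since each $R_g$ has finite length, the union of a chain of good ideals is good.
Let $I$ be a maximal good ideal, and put $Q=R/I$.

Suppose $I_1$ and $I_2$ are graded ideals strictly containing $I$, with $I_1I_2\subset I$.
In case (1), we have $R_g\subset I_1$ and $R_h\subset I_2$ for some $g,h$, so $R_{g+h}\subset I$.
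In case (2), some $K_g(I_1)$ and some $K_h(I_2)$ are nonzero, and their tensor product lies in $K_{g+h}(I)$.
Both conclusions contradict the choice of $I$.
Since $(QX)(QY)=Q(XY)$, it follows that nonzero homogeneous subobjects $X,Y\subset Q$ have $XY\neq0$.
For arbitrary subobjects of finite length, apply this to their highest nonzero projections.
Thus $Q$ is a domain.

Theorem \ref{thm:Generic} now gives a point $(A,f)$ of $R_\bbK$ for some $\bbK\supset k$.
Note that $f\neq0$ because $Q_1\neq0$.

\underline{Step 2: Faithfulness in case (2).}
Suppose $\tilde f$ factors through $(FL_1/U)\otimes_AFL_2$ with $U\neq0$.
The $A$-linear extension of $f^{(g)}$ is $\tilde f^{\otimes g}$.
The shuffle identifying $(FL_1\otimes_AFL_2)^{\otimes g}$ with $(FL_1)^{\otimes g}\otimes_A(FL_2)^{\otimes g}$ is built from the half-braiding of $FL_2$, which is natural for all maps of $A$-modules.
Hence $\tilde f^{\otimes g}$ factors through $(FL_1/U)^{\otimes g}\otimes_A(FL_2)^{\otimes g}$.

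The left kernel of $f^{(g)}$ therefore contains the kernel of $(L_1)_\bbK^{\otimes g}\to(FL_1/U)^{\otimes g}$.
As an object of $\cB_\bbK$, the target has Frobenius--Perron dimension at most $\FPdim(A)(D-1)^g$.
Consequently, the $\bbK$-linear map
\[
\Phi_g:H_g(\cV)\otimes\bbK\longrightarrow\Hom_k\big(H_g(\cW)^*,\ \cB_\bbK(P_\bbK\to A)\big)
\]
defined by $f^{(g)}$ has rank $r_g\leq C(D-1)^g$, with $C$ independent of $g$.
On the other hand, $\Phi_g$ is injective on the $k$-subspace $H_g(\cV)$, by $K_g(I)=0$ and the injectivity in Theorem \ref{thm:Generic}.

To compare these two facts, embed $A$ in $J_\bbK$ for an injective object $J\in\cB$.
Extend $m(f\otimes1):L_\bbK\otimes A\to A$ to a map $\mu:L_\bbK\otimes J_\bbK\to J_\bbK$, and let $u:\one\to J_\bbK$ be the unit of $A$.
There is a finite dimensional $k$-subspace $E\subset\bbK$ with
\[
\mu\in\cB(L\otimes J\to J)\otimes E,\qquad u\in\cB(\one\to J)\otimes E.
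\]
Now $f^{(g)}$ is a composite of $u$ and $g$ copies of $\mu$.
So, in bases defined over $k$, the matrix of $\Phi_g$ has entries in the span $E^{g+1}$ of the products of $g+1$ elements of $E$.
Choose $r_g$ rows spanning the row space of this matrix.
They define an injective $k$-linear map $H_g(\cV)\to(E^{g+1})^{\oplus r_g}$.
Therefore
\[
\dim H_g(\cV)\leq C(D-1)^g\dim_kE^{g+1}.
\]
The last factor grows polynomially in $g$, while the left side is at least a positive constant times $D^g$.
This contradiction shows that $(A,f)$ is faithful.

\underline{Step 3: Descent to $k$.}
Identify objects of $\cB$ with $\End(P)$-modules, and fix the dimension of the module $A$.
The module structure, multiplication, unit, and $f$ are then given by finitely many matrices satisfying polynomial equations over $k$.
Invariance of all the $f^{(g)}$ is a Zariski closed condition.
The remaining conditions in Definition \ref{defn:Point} say that $f\neq0$, that $A$ has no nonzero proper ideal, that no proper subalgebra contains $\im f$, and, in case (2), that there is no submodule $U$.
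These quantify over subspaces of vector spaces of bounded dimension, so they are constructible.
A constructible set over $k$ which has a $\bbK$-point has a $k$-point.
\end{proof}

\section{From points to enriched categories}
\label{sec:Enrichment}

Fix a point $(A,f)$ of $R$, and put $\cT=\cB_A$ and $\cM=\cB_A^\loc$.

\subsection{A symmetric category of local modules}

\begin{defn}
For $X\in\cB$, let $f_X=(1\otimes f)\delta_X:X\to X\otimes A$, and let $\varphi_X\in\End_\cT(FX)$ be its $A$-linear extension.
Put $N_X=\im\varphi_X$.
Let $\cE\subset\cT$ be the tensor subcategory generated by all the $N_X$.
\end{defn}

Since $f\neq0$, some $N_X$ is nonzero.
Write $\varphi_X=\iota_X\pi_X$, with $\pi_X:FX\to N_X$ an epimorphism and $\iota_X:N_X\to FX$ a monomorphism.
The $A$-linear extension of $fi_X$ is
\begin{equation}
\label{eq:Factor}
\tilde f\circ F(i_X)=\ev_{FX}(1\otimes_A\varphi_X)=\ev_{N_X}(\iota_X^\vee\otimes_A\pi_X),
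\end{equation}
and $\iota_X^\vee:F(X^\vee)\to N_X^\vee$ is an epimorphism.

\begin{lem}
\label{lem:Symmetric}
Every object of $\cE$ is local and has trivial twist, and $\cE$ is a symmetric subcategory of $\cM$.
\end{lem}
\begin{proof}
By (M2), $\theta_Af^{(g)}=f^{(g)}\theta_{L^{\otimes g}}=f^{(g)}$ for all $g$, so $\theta_A=1$.

Next, apply (M2) in genus $g+1$ to the full twist on the last $2g+1$ strands.
It shows that
\[
m(fi_X\otimes f^{(g)}):X^\vee\otimes X\otimes L^{\otimes g}\to A
\]
is invariant under $1\otimes\theta_{X\otimes L^{\otimes g}}$.
Bending the strand $X^\vee$ and using naturality of $\theta$, we get
\[
\varphi_X\theta_{X\otimes A}(1\otimes f^{(g)})=\varphi_X(1\otimes f^{(g)}).
\]
The $f^{(g)}$ are jointly epimorphic, so $\varphi_X\theta_{X\otimes A}=\varphi_X$, which means $\theta_{N_X}=1$.
A module $N$ with trivial twist is local, since
\[
\rho_Nc^2_{N,A}=\rho_N\theta_{N\otimes A}=\theta_N\rho_N=\rho_N.
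\]
Thus $\cE\subset\cM$.

By \eqref{eq:Factor}, $f^{(2)}(i_X\otimes i_Y)$ is a composite
\[
X^\vee\otimes X\otimes Y^\vee\otimes Y
\longrightarrow
N_X^\vee\otimes_AN_X\otimes_AN_Y^\vee\otimes_AN_Y
\xrightarrow{\ev\otimes\ev}A.
\]
The first map intertwines the double braidings of the two middle factors, and its image generates the target as an $A$-module.
By (M2), it follows that
\[
(\ev\otimes\ev)(1\otimes c^2_{N_X,N_Y^\vee}\otimes1)=\ev\otimes\ev
\]
in $\cM$.
By rigidity, $c^2_{N_X,N_Y^\vee}=1$.
Centralizers are tensor subcategories, so $\cE$ is symmetric.
Finally, $\theta$ restricts to a tensor automorphism of $\id_\cE$ which is trivial on generators, so it is trivial.
\end{proof}

\subsection{The symmetric category is its own centralizer}

\begin{prop}
\label{prop:Lagrangian}
The centralizer of $\cE$ in $\cM$ is $\cE$.
\end{prop}
\begin{proof}
Suppose $M\in\cM$ centralizes $\cE$, and put $e=\rho_M(1\otimes f):M\otimes L\to M$.
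By \eqref{eq:Factor}, the map $e(1\otimes i_Y)$ factors through $M\otimes_AN_Y^\vee\otimes_AN_Y$.
There the double braiding of $M$ and $N_Y^\vee$ is trivial.
This holds for all $Y$, so
\begin{equation}
\label{eq:Transparent}
e\,\Omega_M=e.
\end{equation}
By (M3), $f=fS$, and so \eqref{eq:S} gives
\begin{equation}
\label{eq:Encircle}
f_X=(1\otimes f)\Omega_X(1\otimes\Lambda)\qquad\text{for all }X\in\cB.
\end{equation}
The hexagon axioms give
\[
\Omega_{X\otimes M}=(1_X\otimes\Omega_M)(1_X\otimes c_{M,L}^{-1})(\Omega_X\otimes1_M)(1_X\otimes c_{M,L}).
\]
We apply \eqref{eq:Encircle} to the object $X\otimes M$ of $\cB$, remove $\Omega_M$ by \eqref{eq:Transparent}, and then apply \eqref{eq:Encircle} to $X$:
\begin{align*}
(1_X\otimes\rho_M)f_{X\otimes M}
&=(1_X\otimes e)\,\Omega_{X\otimes M}\,(1_{X\otimes M}\otimes\Lambda)\\
&=(1_X\otimes e\,c_{M,L}^{-1})\big(\Omega_X(1_X\otimes\Lambda)\otimes1_M\big)\\
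&=(1_X\otimes\lambda_M)(f_X\otimes1_M).
\end{align*}
Under $X\otimes M=FX\otimes_AM$, the last map is $\varphi_X\otimes_A1_M$, whose image is $N_X\otimes_AM$.
The image of the first map lies in $(1_X\otimes\rho_M)(N_{X\otimes M})$, which is a quotient module of $N_{X\otimes M}$.
Hence $N_X\otimes_AM\in\cE$.

Now choose $X$ with $N_X\neq0$.
Then $M$ is a quotient of $N_X^\vee\otimes_AN_X\otimes_AM$, so $M\in\cE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Enrichment}]
By Lemma \ref{lem:Hypotheses} and Proposition \ref{prop:Points}, $R$ has a point.
Form $\cT$, $\cM$, and $\cE$ as above.
Theorem \ref{thm:Cited}(3) gives $Z(\cT)\simeq\cV\boxtimes\cW^\rev\boxtimes\cM^\rev$.
By Proposition \ref{prop:Lagrangian} and \eqref{eq:Centralizer}, $\FPdim(\cM)=\FPdim(\cE)^2$.
The subcategories $\cV\boxtimes\cE$ and $\cW^\rev\boxtimes\cE$ of $Z(\cT)$ centralize each other, and the product of their dimensions is $\FPdim Z(\cT)$.
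By \eqref{eq:Centralizer}, each is the centralizer of the other.
\end{proof}

\begin{cor}
\label{cor:CharZero}
In Theorem \ref{thm:Enrichment}, suppose $k$ has characteristic zero.
Then $\cV\boxtimes\cW^\rev$ is Witt equivalent to one of the sixteen nondegenerate braided fusion categories of dimension $4$ containing $\sVec$.
\end{cor}
\begin{proof}
By \cite{Del}, there is a surjective symmetric tensor functor $\cE\to\cE_1$, where $\cE_1$ is $\Vect$ or $\sVec$.
By Theorem \ref{thm:Cited}(4), $\cE_1=\cE_O$ for a simple commutative algebra $O\in\cE$.
The category $\cM_O^\loc$ is nondegenerate, contains $\cE_1$, has dimension $\FPdim(\cE_1)^2$, and is Witt equivalent to $\cB$.
If $\cE_1=\Vect$, the Witt class is trivial, and is that of $Z(\sVec)$.
Otherwise, double braiding with the odd line grades $\cM_O^\loc$ by $\mathbb Z/2$, with trivial component $\sVec$ by \eqref{eq:Centralizer}.
So its unit is projective, and it is one of the sixteen fusion categories listed in \cite{Kit}.
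\end{proof}

\section{From faithful points to condensation}
\label{sec:Condensation}

We keep the notation of \S\ref{sec:Enrichment}.
Put $\cD=\cW^\rev\boxtimes\cE\subset Z(\cT)$, and let $G:\cD\to\cT$ be the forgetful functor, so $G(Y\boxtimes E)=FY\otimes_AE$.

\begin{lem}
\label{lem:Surjective}
If $(A,f)$ is faithful, then $G$ is surjective.
\end{lem}
\begin{proof}
Every object of $\cT$ is a quotient of some $FX\otimes_AFY$ with $X\in\cV$ and $Y\in\cW^\rev$.
So it suffices to embed each such $FX$ in an object of the image of $G$.

For $Y\in\cW^\rev$, the map $\pi_{X\otimes Y}$ has a mate
\[
FX\to N_{X\otimes Y}\otimes_AF(Y^\vee)\cong G(Y^\vee\boxtimes N_{X\otimes Y}).
\]
Let $U\subset FX$ be the intersection of the kernels of these mates.
Finitely many $Y$ already cut out $U$, so we must show that $U=0$.

The map $\pi_{X\otimes Y}$ vanishes on $U\otimes_AFY$.
By \eqref{eq:Factor}, $\tilde f\circ F(i_{X\otimes Y})$ vanishes on
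\[
F(Y^\vee)\otimes_AF(X^\vee)\otimes_AU\otimes_AFY.
\]
Now $i_{X\otimes Y}=(i_X\otimes i_Y)(c_{Y^\vee,X^\vee\otimes X}\otimes1)$, where $i_X$ and $i_Y$ denote the structure maps of $L_1$ and $L_2$.
By naturality of the half-braiding of $F(Y^\vee)$, and since the $i_Y$ are jointly epimorphic, $\tilde f$ vanishes on $U_1\otimes_AFL_2$, where
\[
U_1=F(i_X)\big(F(X^\vee)\otimes_AU\big)\subset FL_1.
\]
Faithfulness gives $U_1=0$.
Applying the counit of $L_1$, we see that $\ev_{FX}$ vanishes on $F(X^\vee)\otimes_AU$.
Hence $U=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Condensation}]
By Lemma \ref{lem:Hypotheses} and Proposition \ref{prop:Points}, we may take $(A,f)$ faithful.
By Lemma \ref{lem:Surjective} and Theorem \ref{thm:Cited}(4), $B=G^R(\one)$ is a simple commutative algebra in $\cD$, and $\cT\simeq\cD_B$.
The centralizer of $\cD$ in $Z(\cT)$ is $\cV\boxtimes\cE$.
Lemma \ref{lem:EnrichedCenter} therefore gives a braided equivalence
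\[
\cV\boxtimes\cE\simeq(\cD_B^\loc)^\rev=(\cW\boxtimes\cE)_B^\loc,\qquad X\boxtimes E\mapsto G^R(FX\otimes_AE).
\]
On $\cE\subset\cD$, this is the free module functor.

We now check the twists.
For $X\in\cV$, $Y\in\cW^\rev$, and $E,E_1\in\cE$, there are natural isomorphisms
\begin{align*}
\cD\big(Y\boxtimes E_1\to G^R(FX\otimes_AE)\big)
&\cong\cT(FY\otimes_AE_1\to FX\otimes_AE)\\
&\cong\cB(X^\vee\otimes Y\to E\otimes_AE_1^\vee).
\end{align*}
By Lemma \ref{lem:Symmetric}, the last target has trivial twist.
So every morphism in the last space is invariant under $\theta_X^\vee\otimes\theta_Y^{-1}$, where $\theta_Y$ is the twist of $\cW$.
Thus $\theta_X$ and $\theta_Y$ act in the same way on the first space.
The objects $Y\boxtimes E_1$ generate $\cD$, so the equivalence preserves twists.
Taking $X$ and $E$ to be units gives $\theta_B=1$.

Finally, $\FPdim(\cT)^2=\FPdim(\cV)\FPdim(\cW)\FPdim(\cE)^2$ by the formula for $Z(\cT)$.
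The formula for $\FPdim(B)=\FPdim(\cD)/\FPdim(\cT)$ follows.
\end{proof}

\begin{remark}
The hypothesis of Theorem \ref{thm:Condensation} can be weakened.
Since $K_{g+h}$ contains both $K_g\otimes L_1^{\otimes h}$ and $L_1^{\otimes g}\otimes K_h$, the sequence $\FPdim(L_1^{\otimes g}/K_g)$ is submultiplicative.
If the conclusion of the theorem fails, then some $K_h$ is nonzero.
Hence there are constants $C$ and $q<1$ such that every intertwiner from $H_g(\cV)$ to a sum of copies of $H_g(\cW)$ has rank at most $Cq^g\dim H_g(\cV)$.
\end{remark}

\section{When the representations are isomorphic}
\label{sec:Equivalence}

\subsection{Koszul twists as a change of base}

\begin{defn}
Let $\cE$ be a finite symmetric tensor category.
We say $\cV$ and $\cW$ are \emph{equivalent over $\cE$} if there is a twist-preserving braided equivalence $\Psi:\cW\boxtimes\cE\to\cV\boxtimes\cE$ whose restriction to $\cE$ is isomorphic to the inclusion as a tensor functor.
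\end{defn}

If $\operatorname{char}k\neq2$, let $\cS=\sVec$.
If $\operatorname{char}k=2$, let $\cS$ be the category of finite dimensional modules over $k[d]/(d^2)$, with $d$ primitive and with $R$-matrix $1+d\otimes d$.
An object of $\cV\boxtimes\cS$ is then a pair $(X,s)$, where $X\in\cV$ and $s\in\End(X)$ satisfies $s^2=1$, respectively $s^2=0$.
The braiding is given by the formulas in the introduction, with $s$ in place of $z$ or $d$.

\begin{lem}
\label{lem:Koszul}
$\cW$ is ribbon equivalent to a Koszul twist of $\cV$ if and only if $\cV$ and $\cW$ are equivalent over $\cS$.
\end{lem}
\begin{proof}
Write $t*s$ for $ts$ if $\operatorname{char}k\neq2$, and for $t+s$ if $\operatorname{char}k=2$.
Let $\cV^t$ be the Koszul twist defined by $t=z$ or $t=d$.
The functor $X\mapsto(X,t_X)$ is a ribbon embedding $\cV^t\to\cV\boxtimes\cS$.
As $\cS$ centralizes everything, it extends to a braided tensor functor $\cV^t\boxtimes\cS\to\cV\boxtimes\cS$.
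The extension sends $(X,s)$ to $(X,t_X*s)$, so it is an equivalence.

Conversely, let $\Psi$ be an equivalence over $\cS$.
The endomorphisms $s$ form a tensor automorphism, respectively a derivation, of the identity functor of $\cW\boxtimes\cS$.
Transport it along $\Psi$ to get $s'$, and let $t$ be the restriction of $s'$ to $\cV$.
On $\cS$, we have $s'=s$.
Hence $s'=t*s$ on all objects $X\boxtimes E$, and so on all objects by naturality.
Now $\Psi(\cW)$ consists of the objects on which $s'$ is trivial.
These are the pairs $(X,t_X)$, which form $\cV^t$.
\end{proof}

\begin{prop}
\label{prop:Descent}
If $\cV$ and $\cW$ are equivalent over some finite symmetric tensor category $\cE$, then they are equivalent over $\cS$.
\end{prop}
\begin{proof}
Let $\cE_0\subset\cE$ be the tensor subcategory of objects whose composition factors are invertible.
Then $\cV\boxtimes\cE_0$ consists of the objects of $\cV\boxtimes\cE$ whose composition factors have the form $X\boxtimes E$ with $E$ invertible.

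Let $Y\in\cW$ be simple, and write $\Psi(Y\boxtimes\one)=X\boxtimes E$ with $X$ and $E$ simple.
Then $\Psi(Y\boxtimes E^\vee)\cong X\boxtimes(E\otimes E^\vee)$ is simple, so $E$ is invertible.
Hence $\Psi$ maps $\cW\boxtimes\cE_0$ into $\cV\boxtimes\cE_0$.
The same argument applies to $\Psi^{-1}$, so $\cV$ and $\cW$ are equivalent over $\cE_0$.

The category $\cE_0$ has integer Frobenius--Perron dimensions, and tensor products of its simple objects are semisimple.
Every finite symmetric tensor category with these properties has a symmetric tensor functor to $\cS$.
This is \cite{Del} in characteristic zero, \cite{EG1} in odd characteristic, and \cite{EG2} in characteristic $2$.
We obtain a surjective symmetric tensor functor $\cE_0\boxtimes\cS\to\cS$ which is the identity on $\cS$.
By Theorem \ref{thm:Cited}(4), it identifies $\cS$ with $(\cE_0\boxtimes\cS)_O$ for a commutative algebra $O$.
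The equivalence $\Psi\boxtimes\id_\cS$ fixes $O$.
Passing to $O$-modules gives an equivalence $\cW\boxtimes\cS\to\cV\boxtimes\cS$ over $\cS$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm:Equivalence}]
\underline{$(1)\Rightarrow(3)$:}
Comparing the growth of dimensions gives $\FPdim(\cV)=\FPdim(\cW)$.
So the algebra $B$ in Theorem \ref{thm:Condensation} has dimension one, and $B=\one$.
Thus $\cV$ and $\cW$ are equivalent over $\cE$.
Now apply Proposition \ref{prop:Descent} and Lemma \ref{lem:Koszul}.

\underline{$(3)\Rightarrow(2)$:}
Let $\Psi$ be an equivalence over $\cS$.
The coend of $\cV\boxtimes\cS$ is $L_\cV\boxtimes L_\cS$.
Its quotient by the ideal generated by the augmentation ideal of $L_\cS$ is the Hopf algebra $L_\cV\boxtimes\one$.
This description uses only the inclusion $\cS\subset\cV\boxtimes\cS$, so we get an isomorphism of Hopf algebras
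\[
\Psi(L_\cW\boxtimes\one)\cong L_\cV\boxtimes\one.
\]
Framed pure braids act trivially in $\cS$.
Their actions on powers of the coend of $\cV\boxtimes\cS$ therefore descend to their actions on powers of $L_\cV$, and likewise for $\cW$.
So our isomorphism respects all these actions, including $\Omega$ and $T$.
It consequently takes a normalized integral to a normalized integral.
With this choice of integrals, it respects $S$ and $\varepsilon T\Lambda$.
By (M3), its $g$-th tensor power is $\Gamma_g$-equivariant.

Let $P_\cS$ be the sum of the indecomposable projectives of $\cS$, and let $P_1$ be a projective generator of $\cV$.
The functor $Y\mapsto\Hom(P_1\boxtimes P_\cS,\Psi(Y\boxtimes\one))$ on $\cW$ is exact and faithful, so it is represented by a projective generator.
For this generator,
\[
H_g(\cW)\cong\Hom(P_1\boxtimes P_\cS,L_\cV^{\otimes g}\boxtimes\one)=H_g(\cV).
\]

\underline{$(2)\Rightarrow(1)$:}
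This is immediate.
\end{proof}

\begin{example}
\label{ex:Semion}
Over $\mathbb C$, let $\cV$ be the semion category, whose nontrivial simple object has self-braiding $i$, twist $i$, and dimension $1$.
In its nontrivial Koszul twist, this object has self-braiding $-i$, twist $i$, and dimension $-1$.
By Theorem \ref{thm:Equivalence}, the two categories have isomorphic representations in every genus.
Their Witt classes are mutually inverse of order $8$ \cite{DMNO}, and so are distinct.
Thus $\cE$ cannot be omitted from Theorems \ref{thm:Enrichment} and \ref{thm:Condensation}.
\end{example}

\begin{remark}
Our proofs leave two questions unanswered.
\begin{enumerate}
\item
For a fixed pair $\cV,\cW$, a single sufficiently large genus is enough in Theorems \ref{thm:Enrichment} and \ref{thm:Condensation}, since $R_g=0$ and $K_g\neq0$ both persist as $g$ grows.
The argument gives no bound on this genus.
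How large must it be, in terms of the Frobenius--Perron dimensions?
\item
We have not proved converses to Theorems \ref{thm:Enrichment} and \ref{thm:Condensation}.
Which categories $\cM$ arise from points of $R$ in positive characteristic?
\end{enumerate}
\end{remark}

\end{document}
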